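\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\jf}{\mathfrak{j}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\eu}{eu}

\begin{document}

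\title{Independent variation of all secondary classes of degree $2q+1$\\
for Haefliger-singular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
MacDonald and McMillan constructed a Chern-Weil homomorphism for Haefliger-singular foliations of codimension $q$. We prove that its characteristic numbers in dimension $2q+1$, the first degree containing secondary classes, obey no constraints: any prescribed real values are attained by such a foliation of $S^{2q+1}$. Hence, in every codimension, the universal characteristic map is injective in degree $2q+1$, with or without a normal framing, and $\pi_{2q+1}(F\Gamma_q)$ surjects onto $\R^{p(q+1)-1}$, where $p$ is the partition function. The proof finds generators for a ring of Chern numbers of Haefliger structures on manifolds with boundary. We also obtain independent families of classes in higher degrees, and independence of the normal Pontryagin classes up to degree $8q/5$.
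\end{abstract}

\section{Introduction}

A smooth Haefliger structure of codimension $q$ is called a \emph{Haefliger-singular foliation} when its charts are submersions on a dense open set. The main theorem of MacDonald and McMillan \cite[Theorem 1.3]{MM} attaches to such a foliation of $M$, with an adapted geometry, a Chern-Weil homomorphism $WO_q\to\Omega^*(M)$ inducing the universal characteristic classes. It does not say which of these classes can be nonzero, or what relations hold among them. In this paper we settle both questions in degree $2q+1$.

\noindent\textbf{The independence problem:}
Let $B\Gamma_q$ be Haefliger's classifying space, and let $F\Gamma_q$ classify Haefliger structures with framed normal bundle. There are universal characteristic maps \cite{BH}
\begin{equation}\label{universal}
H^d(WO_q)\longrightarrow H^d(B\Gamma_q;\R),\qquad H^d(W_q)\longrightarrow H^d(F\Gamma_q;\R),
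\end{equation}
and it is a classical problem to decide whether they are injective. For $d\le 2q$ the only classes are Pontryagin classes. Secondary classes first occur for $d=2q+1$, where $H^{2q+1}(W_q)$ has dimension $p(q+1)-1$. Here $p(n)$ is the number of partitions of $n$. In this degree one can ask for more than injectivity, namely that the classes \emph{vary independently}: evaluation on integral cycles should be onto the dual vector space.

\noindent\textbf{Earlier results:}
Independent variation of all classes of degree $2q+1$ is due to Thurston \cite{T72} for $q=1$ and to Rasmussen \cite{Ra} for $q=2$. The transversely holomorphic analogue is due to Baum and Bott \cite{BB}. For real foliations of higher codimension, locally homogeneous examples \cite{Ba,KT} give linear independence of some classes, and Heitsch's residues \cite{He} give independent variation of a large family. For $q$ odd, those residues evaluate a polynomial on eigenvalues occurring in equal pairs, and this misses classes already when $q=3$. Hurder extended the known families to higher degrees \cite{Hu81} and realised them on spheres \cite{Hu85}; McMillan \cite{Mc} gives a realisation on spheres by surgery. Fuks announced general nontriviality results in the note \cite{Fu}, but we know of no complete proof of them, and the recent accounts \cite{Hu23,Hu24} record only partial results.

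\noindent\textbf{The full result in degree $2q+1$:}
Our main theorem has no restriction on the codimension or on the classes.

\begin{thm}\label{main}
Let $q\ge1$, and let $\mu$ be any linear functional on $H^{2q+1}(W_q)$. There is a Haefliger-singular foliation $\F$ of codimension $q$ on $S^{2q+1}$, with framed normal bundle, such that
\[
\int_{S^{2q+1}}a(\F)=\mu(a)\qquad\text{for all }a\in H^{2q+1}(W_q).
\]
Consequently the evaluation map $\pi_{2q+1}(F\Gamma_q)\to\R^{p(q+1)-1}$ is onto, and both maps \eqref{universal} are injective for $d=2q+1$.
\end{thm}

In particular, the integrals of the Chern-Weil forms of \cite{MM} realise every functional on $H^{2q+1}(WO_q)$. The sphere may be replaced by any closed oriented $(2q+1)$-manifold, and the foliation may be taken regular if that manifold has $q$ pointwise independent vector fields (Corollary \ref{regular}). In other degrees we prove the following; the notation is recalled in Section \ref{background}.

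\begin{thm}\label{other}
\begin{enumerate}
\item Consider the classes $h_ih_Ic_J$, where $h_ic_J$ is an element of the Vey basis of degree $2q+1$ and $I$ is any set of even integers strictly between $i$ and $q$. In each degree, these classes vary independently on $F\Gamma_q$. The second map in \eqref{universal} is injective for $d\le 2q+2$, and also for $d=2q+4$ if $q\ge3$.
\item The first map in \eqref{universal} is injective for $d\le 8q/5$.
\end{enumerate}
\end{thm}

The range previously available in (2) was $d\le q+2$, by Thurston's connectivity theorem \cite{T74a}, with further independent monomials found by Lawson and Hurder \cite[Section 2]{Hu24}. We do not prove injectivity of \eqref{universal} in all degrees. Section \ref{discussion} describes what is left.

\noindent\textbf{Method:}
By Stokes' theorem, the secondary numbers of a codimension-$q$ structure that bounds in codimension $q+1$ are Chern numbers of the filling. We call such fillings \emph{blocks}. Blocks can be multiplied, and their Chern numbers multiply as in complex cobordism. So, as in the work of Thom and Milnor on cobordism rings, it is enough to find generators, which are recognised by very few numbers. Two families are needed in each dimension. Most come from twisting a flat disc bundle by a line bundle. This step combines the residue calculations of \cite{BB,He} with the damping of a flow near a boundary, as in Thurston's examples \cite{Mi}. One exceptional family comes from hyperbolic cone-manifolds.

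\noindent\textbf{Outline:}
Section \ref{background} collects known facts. Section \ref{blocks} introduces blocks and their products. Sections \ref{discs} and \ref{three} construct the generators, and Section \ref{proofs} proves the theorems.

\section{Background}\label{background}

Manifolds may be disconnected and may have boundary. All Haefliger structures are smooth.

\subsection{The truncated Weil algebras}

Give $c_i$ weight $i$ and degree $2i$. The algebra $W_q$ is the quotient of
\[
\Lambda(h_1,\dots,h_q)\otimes\R[c_1,\dots,c_q],\qquad dh_i=c_i,
\]
by the ideal generated by polynomials in the $c_i$ of weight greater than $q$. Its subalgebra $WO_q$ uses only the $h_i$ with $i$ odd. As in \cite{MM}, $c_i$ stands for the power sum $\Tr(R^i)$.

Let $V_n$ be the weight-$n$ part of $\R[c_1,c_2,\dots]$, and let $P_n\subset V_n$ be spanned by the monomials other than $c_n$. If $e_n\in V_n$ is the $n$th elementary symmetric function, written in power sums, then $V_n=P_n\oplus\R e_n$.

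\begin{lemma}\label{weil}
The rule $T(c_ic_J)=[h_ic_J]$ defines an isomorphism $T\colon P_{q+1}\to H^{2q+1}(W_q)$, and $H^{2q+1}(WO_q)$ injects into $H^{2q+1}(W_q)$. Moreover $H^d(W_q)=0$ for $0<d\le2q$ and for $d=2q+2$. For $d\le 2q$, the space $H^d(WO_q)$ is the degree-$d$ part of $\R[c_2,c_4,\dots]$.
\end{lemma}

\begin{proof}
Before truncation the first algebra is acyclic, and the second has cohomology the polynomials in the even $c_i$. In both cases the truncating ideal vanishes below degree $2q+2$, equals $P_{q+1}$ in degree $2q+2$, and equals $h_1P_{q+1}$ in degree $2q+3$, where $d$ is injective. The claims follow from the long exact sequences, $T$ being the inverse of the connecting map.
\end{proof}

The \emph{Vey basis} of $H^{>0}(W_q)$ consists of the monomials $h_{i_1}\cdots h_{i_s}c_J$ with $i_1<\dots<i_s$, with $|J|\le q<i_1+|J|$, and with $i_1\le\min J$. Here $|J|$ is the weight of $c_J$; see \cite[Section 3]{Hu24}.

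\subsection{Bott connections on Haefliger structures}

Let $\F$ be a codimension-$q$ Haefliger structure with charts $f_a$ and transition germs $\gamma_{ab}$. Its normal bundle $\nu$ has local \emph{chart frames}, related by the matrices $D\gamma_{ab}\circ f_b$. The components of the $df_a$ locally generate a differential ideal $\I$ of forms, and $\I^{q+1}=0$.

Call a connection on $\nu$ a \emph{Bott connection} if its matrices in chart frames have entries in $\I$. The entries of $d(D\gamma_{ab}\circ f_b)$ lie in $\I$, so the condition does not depend on the chart. Bott connections exist by partitions of unity, pull back under all smooth maps, and have curvature $R$ with entries in $\I$. For two of them, and $\phi\in V_k$, the usual transgression formula gives
\begin{equation}\label{transgression}
\phi(\nabla^1)-\phi(\nabla^0)=d\tau,\qquad \tau\in\I^k .
\end{equation}

Send $c_i$ to $\Tr(R^i)$, and send $h_i$ to its transgression relative to a metric connection ($i$ odd) or to the flat connection of a framing (all $i$). This defines homomorphisms from $WO_q$ and $W_q$ to differential forms. In cohomology they are independent of the choices of connection and metric. By Haefliger's graph construction, $\F$ is the pullback of a regular foliation \cite[proof of Corollary 5.5]{MM}, so they induce the universal classes \eqref{universal}. They therefore agree in cohomology with the homomorphism of \cite{MM}.

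This is Bott's argument \cite{Bo}, and we claim no novelty for it. We use that it needs neither density of the regular set nor a bound on the dimension.

\subsection{Classifying spaces}

Write $B\Gamma_q^+$ for the transversely oriented classifying space, so that $F\Gamma_q$ is the homotopy fibre of $B\Gamma_q^+\to B\SO(q)$. Adding a constant chart coordinate defines \emph{stabilisation} from codimension $q$ to codimension $q+1$. Maps from a compact manifold to these spaces are represented by smooth Haefliger structures, also relative to a collar on which one is given. This follows from the graph construction and smooth approximation. We use two theorems.

\begin{thm}[Mather, Thurston \cite{T74a}]\label{connected}
The space $F\Gamma_q$ is $(q+1)$-connected.
\end{thm}

\begin{thm}[Thurston \cite{T72}]\label{thurston}
The class $h_1c_1$ maps $\pi_3(F\Gamma_1)$ onto $\R$.
\end{thm}

\section{Blocks and their Chern numbers}\label{blocks}

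\subsection{Blocks}

\begin{defn}
An \textbf{$n$-block} is a compact oriented $2n$-manifold $Z$ with a codimension-$n$ Haefliger structure of the form $\F'\times t$ on a collar of $\partial Z$. Here $t\le0$ is the collar coordinate, and $\F'$ is a codimension-$(n-1)$ structure on $\partial Z$. Thus $\nu=\nu'\oplus\R\partial_t$ on the collar. The block is \textbf{framed} if $\nu$ has a framing which on the collar consists of a framing of $\nu'$ followed by $\partial_t$.
\end{defn}

Define $[Z]\in V_n^*$ by $\langle Z,\phi\rangle=\int_Z\phi(\nabla)$, for a Bott connection $\nabla$. The ideal $\I^n$ pulls back to zero on $\partial Z$. By \eqref{transgression}, therefore, $[Z]$ does not depend on $\nabla$.

\begin{lemma}\label{stokes}
For every block and every monomial $c_1c_J\in P_n$ one has $\int_{\partial Z}h_1c_J=\langle Z,c_1c_J\rangle$. If $Z$ is framed, then
\[
\int_{\partial Z}T\phi=\langle Z,\phi\rangle\quad\text{for all }\phi\in P_n,\qquad\qquad\langle Z,e_n\rangle=0 .
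\]
\end{lemma}

\begin{proof}
Choose $\nabla$ of the form $\nabla'\oplus d$ on the collar, and a metric making $\partial_t$ a unit normal to $\nu'$ there. The transgression forms on $Z$ then restrict to those of $\F'$, and Stokes' theorem gives the first two formulae.

In the framed case there is a connection that agrees with $\nabla$ on the collar and makes the last vector of the framing parallel everywhere. Its curvature has zero determinant. Its transgression form to $\nabla$ vanishes on $\partial Z$, so $\langle Z,e_n\rangle=0$.
\end{proof}

\begin{ex}\label{theta}
Suppose that the stabilisation of a framed structure $\F'$ on $S^{2n-1}$ is null-homotopic in $F\Gamma_n$. Then $\F'\times t$ extends to make $D^{2n}$ a framed $n$-block. Since $\pi_3(F\Gamma_2)=0$, Theorem \ref{thurston} gives for every $c\in\R$ a framed $2$-block $\Theta_c$ with $\langle\Theta_c,c_1^2\rangle=c$.
\end{ex}

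\subsection{Products}

\begin{lemma}\label{round}
Let $X$ be a compact oriented $2n$-manifold with corners, whose boundary consists of two faces with collar coordinates $t_1,t_2\le0$. Suppose $X$ has a codimension-$n$ Haefliger structure of the form $\F_i\times t_i$ on the $i$th collar, and of the form $\F_{12}\times(t_1,t_2)$ on their intersection.
\begin{enumerate}
\item Rounding the corner gives a block $Z$ with $\langle Z,\phi\rangle=\int_X\phi(\nabla)$ for every Bott connection $\nabla$ on $X$.
\item Suppose $\nu$ has a nowhere vanishing section $s$ that equals $\partial_{t_1}$ on the first collar and is pointwise independent of $\partial_{t_2}$ on the second. If $\nu/\R s$ is trivial, then $Z$ can be framed.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace the corner of the quadrant $\{t_1,t_2\le0\}$ by a smooth convex curve, and take coordinates $(t',t)$ along and normal to this curve. The change from $(t_1,t_2)$ to $(t',t)$ is a change of Haefliger chart. So near the rounded part of the boundary the structure is $(\F_{12}\times t')\times t$, and $Z$ is a block.

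The integral over $X$ is independent of $\nabla$, since $\I^n$ vanishes on both faces. Choose $\nabla$ to be pulled back from the corner locus on a neighbourhood of $X\setminus Z$. Then $\phi(\nabla)$ vanishes there, which proves (1).

Along $\partial Z$, the vector $\partial_t$ is a nonnegative combination of $\partial_{t_1}$ and $\partial_{t_2}$, so it is never a negative multiple of $s$. A linear homotopy, cut off in a collar, deforms $s$ through nowhere vanishing sections until it equals $\partial_t$ near $\partial Z$. The quotient bundle remains trivial. Trivialising a complement that agrees with $\nu'$ near $\partial Z$ proves (2).
\end{proof}

Make $H=\bigoplus_n V_n^*$ a graded ring by dualising the coproduct $c_i\mapsto c_i\otimes1+1\otimes c_i$. It is the polynomial ring on $\sigma_1,\sigma_2,\dots$, where $\sigma_k$ takes the value $1$ on $c_k$ and $0$ on the other monomials.

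\begin{prop}\label{product}
The rounded product of blocks $Z_1,Z_2$ is a block with class $[Z_1][Z_2]$. It can be framed if $Z_1$ is a framed $n_1$-block with $n_1\ge2$ and $\nu_2\oplus\R$ is trivial.
\end{prop}

\begin{proof}
Apply Lemma \ref{round} with the direct sum connection, for which the forms $c_i$ add. For the framing, let $s$ be the last vector of the framing of $\nu_1$. Then $\nu/\R s\cong\R^{n_1-1}\oplus\nu_2$ is trivial.
\end{proof}

\section{Twisted disc bundles}\label{discs}

\subsection{Foliated line bundles}

A \emph{foliated line bundle} $L$ over a Haefliger structure is given by positive smooth germs $g_{ab}$ such that the maps $(\xi,w)\mapsto(\gamma_{ab}(\xi),g_{ab}(\xi)w)$ form a cocycle. A Bott connection on $L$ is one whose forms in the defining frames lie in $\I$. We write $x$ for its curvature. Over a block, we require that on the collar $L$ be pulled back from a foliated line bundle over $\F'$.

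Section \ref{blocks} applies equally to polynomials in $x$ and the $c_i$, with $x$ of weight one. On a product we take the tensor product of the line bundles. We need two examples.
\begin{itemize}
\item Every block carries $L=|\det\nu|^m$, with $x=mc_1$.
\item Let $A_a$ be the annulus $S^1\times[0,1]$, foliated by circles. Let $L$ have holonomy $e^{g(t)}$ around the circle at height $t$, with $g$ constant near each end. This is a $1$-block with trivial $\nu$ and $c_1=0$. By choosing $g(1)-g(0)$ we arrange that $\int x=a$, for any $a\in\R$.
\end{itemize}

\subsection{The construction}

Fix a smooth function $v$ on $\R$ with $v=1$ on $(-\infty,-1]$, with $v>0$ on $(-\infty,0)$, and with $v=0$ on $[0,\infty)$. Let $\Phi_t$ be the flow of $v(r)\partial_r$. The group $\GL_2^+(\R)$ acts smoothly on $C=S^1\times\R$ by
\begin{equation}\label{action}
g\cdot(\theta,r)=\big(g\theta/|g\theta|,\ \Phi_{\log|g\theta|}(r)\big).
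\end{equation}
The map $z\mapsto(z/|z|,\Phi_{\log|z|}(-1))$ identifies $\R^2\setminus\{0\}$ equivariantly with $\{r<0\}\subset C$. Gluing along it gives a $\GL_2^+(\R)$-surface $N=\R^2\cup C$. Let $\bar N\subset N$ be the closed disc bounded by $\{r=1\}$. On its collar $\{r>0\}$, the group preserves $r$ and the positive scalars act trivially.

Let $\Sigma$ be a closed hyperbolic surface of genus $3$. Lift its holonomy to $\SL_2(\R)$, and let $E$ be the associated flat plane bundle. Its Euler number is $\pm2$, so $E\oplus\R$ is trivial. The bundle $SE$ of rays in $E$ carries Roussarie's codimension-one foliation $\F_S$ \cite{GV}, with ideal $\I_S$.

Choose a metric on $E$, and let $u$ be the tautological unit vector over $SE$. Put $\eta_0=\langle\nabla^Eu,u\rangle$. The form $\nabla^Eu-\eta_0u$ has coefficients in $\I_S$, and $\eta_0$ is a Bott connection form for the tautological line bundle. The normal bundle $\nu_S$ is the $(-2)$nd power of that line bundle. Hence
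\[
\kappa:=\int_{SE}\eta_0\wedge d\eta_0\neq0,
\]
because $4\kappa$ is Roussarie's Godbillon-Vey number.

Now let $Z$ be a $k$-block with a foliated line bundle $L$. We allow $k=0$, with $Z$ a point. Let $X\to Z\times\Sigma$ be the $\bar N$-bundle associated to $E\otimes L$. It has a Haefliger structure of codimension $k+2$, with transitions
\[
(\xi,z)\longmapsto\big(\gamma_{ab}(\xi),\ g_{ab}(\xi)\,\gamma\cdot z\big),\qquad\gamma\in\pi_1\Sigma .
\]
Where $r>0$, this is the product of the structure of $Z$ with $\F_S\times r$. So Lemma \ref{round} applies, and gives a $(k+2)$-block $D(Z,L)$.

The normal bundle of $X$ is an extension of $\nu_Z$ by the vertical bundle $\nu_v$, which is isomorphic to the pullback of $E$. If $Z$ is framed and $k\ge2$, then $D(Z,L)$ can be framed. Indeed, apply Lemma \ref{round}(2) to a lift $s$ of the last framing vector of $Z$; the quotient $\R^{k-1}\oplus\nu_v$ is trivial.

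Given Bott connections on $\nu_Z$ and $\nu_v$, a partition of unity produces a Bott connection on the extension that preserves $\nu_v$ and induces them. For this connection, $c_i=c_i(\nu_Z)+c_i(\nu_v)$.

\subsection{The fibre integral}

\begin{lemma}\label{fibre}
Orient the four-dimensional fibre of $X\to Z$ by $dr$ followed by the orientation of $SE$. Given a Bott connection on $L$, there is a Bott connection on $\nu_v$ such that
\[
\int_{X/Z}\psi(R)=\kappa\,\psi(\id)\,x^{j-2}
\]
for every invariant polynomial $\psi$ on $\mathfrak{gl}_2(\R)$ of degree $j\ge2$.
\end{lemma}

\begin{proof}
Choose a global positive frame $l$ of $L$, with connection form $y$, and put $\eta=\eta_0+y$. Let $\mathbf e$ be the Euler vector field of $E\otimes L$. Off the zero section, write $\mathbf e=e^\rho u\otimes l$, so that $r=\Phi_\rho(-1)$ and $\mathbf e=v(r)\partial_r$. We build the connection on three successive regions.

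\emph{The region $\rho\le-2$.} The tensor product connection $\nabla^0$ on $\nu_v=E\otimes L$ is a Bott connection with curvature $x\cdot\id$. The form $\nabla^0\mathbf e$ has coefficients in $\I$, so
\[
\zeta:=\langle\nabla^0\mathbf e,\mathbf e\rangle/|\mathbf e|^2=d\rho+\eta
\]
lies in $\I$. Let $\chi(\rho)$ rise from $0$ to $1$ on $[-4,-3]$, and use the Bott connection $\nabla^0-\chi\zeta\cdot\id$. Its curvature is $\omega\cdot\id$, where
\[
\omega=(1-\chi)x-\chi\,d\eta_0-d\chi\wedge\zeta .
\]
The part of $\omega^j$ of fibre degree four is
\[
j(j-1)\,\chi(1-\chi)^{j-2}\,d\chi\wedge\eta_0\wedge d\eta_0\wedge x^{j-2}.
\]
Since $j(j-1)\int_0^1\chi(1-\chi)^{j-2}d\chi=1$, this region contributes $\kappa\,\psi(\id)\,x^{j-2}$.

\emph{The region $-2\le\rho\le-1$.} Identify $E$ with $\nu_v$ by $w\mapsto e^\rho w\otimes l$. The connection just built becomes $\nabla^E-\eta_0$, and $\mathbf e$ becomes $u$. Put $B=-(\nabla^Eu-\eta_0u)\otimes u^*$, and use $\nabla^E-\eta_0+\chi_1(\rho)B$, where $\chi_1$ rises from $0$ to $1$ inside this region. Both $B$ and $d\eta_0$ lie in $\I_S$. So this is a Bott connection whose curvature lies in $\I_S$. As $\I_S^2=0$, the region contributes nothing. At its outer end, $\mathbf e=\partial_r$ is parallel.

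\emph{The region $-2\le r\le1$.} Here $\nu_v$ is an extension of $\nu_S$ by $\R\partial_r$. We claim that
\begin{equation}\label{radial}
\nabla\partial_r=v'(r)\,\eta\,\partial_r
\end{equation}
is a Bott connection on the subbundle. By \eqref{action}, a local radial chart coordinate is $\tilde r=\Phi_\lambda(r)$, where $\lambda$ is a function on $Z\times SE$ with $d\lambda\equiv\eta$ modulo $\I$. Put $J=\partial_r\Phi_\lambda(r)$, so that $\partial_r=J\partial_{\tilde r}$ and $v(r)J=v(\tilde r)$. Then $dr\equiv-v\,d\lambda$ modulo $\I$, and
\[
d\log J\equiv\big(v'(\tilde r)-v\,\partial_r\log J\big)\,d\lambda=v'(r)\,d\lambda .
\]
This proves the claim.

Continue the connection on $\nu_v$ as a Bott connection that induces \eqref{radial} on the subbundle and, on $\nu_S$, the connection already obtained, which is pulled back from $SE$. Let $x_S$ be the curvature of the latter. Then $\psi(R)$ is a combination of forms $x_S^a\,(d(v'\eta))^b$. The part of such a form containing $dr$ is zero if $b=0$, and otherwise equals
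\[
d\big((v')^b\big)\wedge\eta\wedge(d\eta)^{b-1}\wedge x_S^a .
\]
Its integral in $r$ vanishes, because $v'=0$ at both ends.
\end{proof}

Polynomials of degree less than $2$ have zero fibre integral for reasons of dimension. Write $D$ for the $2$-block obtained when $Z$ is a point. Lemma \ref{fibre} gives
\begin{equation}\label{small}
\langle D,e_2\rangle=\kappa,\qquad
\langle D(A_a,L),c_1^3\rangle=8\kappa a,\qquad
\langle D(A_a,L),c_1c_2\rangle=4\kappa a .
\end{equation}
The normal bundle of $D$ satisfies $\nu\oplus\R\cong\R^3$.

\begin{prop}\label{large}
For $n\ge4$, the pair of numbers $(c_n,\ c_1c_{n-1})$ takes every value in $\R^2$ on framed $n$-blocks.
\end{prop}

\begin{proof}
Put $k=n-2$, and let $Z$ be a framed $k$-block. The forms $c_n(\nu_Z)$ and $c_{n-1}(\nu_Z)$ vanish, so Lemma \ref{fibre} gives
\[
\langle D(Z,L),c_n\rangle=2\kappa\int_Zx^k,\qquad
\langle D(Z,L),c_1c_{n-1}\rangle=4\kappa\int_Zx^k+2\kappa\int_Zc_1x^{k-1}.
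\]
Let $Z$ be the product of $\Theta_c$, carrying $|\det\nu|^m$, with $k-2$ copies of $A_1$. It is framed by Proposition \ref{product}, and
\[
\Big(\int_Zx^k,\ \int_Zc_1x^{k-1}\Big)=c\,\Big(\tfrac12k!\,m^2,\ (k-1)!\,m\Big).
\]
The choices $m=1$ and $m=2$ give two distinct lines as $c$ ranges over $\R$. Disjoint unions give the whole plane.
\end{proof}

\section{Framed blocks of dimension six}\label{three}

Put $\beta=(h_1c_1^2,\,h_1c_2)$. Rasmussen \cite{Ra} proved that these two classes vary independently. We need this to happen on cycles that bound in codimension three, so we give a direct construction, modelled on Thurston's use of cone angles in \cite{T72}.

\begin{prop}\label{kernel}
The kernel of $H_5(B\Gamma_2^+;\Z)\to H_5(B\Gamma_3^+;\Z)$ is mapped onto $\R^2$ by $\beta$.
\end{prop}

\begin{proof}
Let $\Lambda\subset\R^2$ be the image. By Lemma \ref{stokes} and \eqref{small}, the boundaries of the blocks $D(A_a,L)$ show that $\Lambda\supset\R(2,1)$. We shall prove that $\Lambda\supset\R(1,0)$.

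Suppose $Y_\alpha$ is a smooth family of closed oriented $5$-manifolds with transversely oriented codimension-two structures. Then $\beta(Y_{\alpha_1})-\beta(Y_{\alpha_0})\in\Lambda$, since adding $\alpha$ as a chart coordinate gives a bordism in codimension three. We construct such a family.

\emph{Step 1: equivariant models.} Let a connected Lie group $G$, with maximal compact subgroup $K$, act on an oriented surface $\mathcal N$ that need not be Hausdorff. Let $F$ be a compact $K$-manifold and $f\colon F\to\mathcal N$ a $K$-equivariant map. Then $[g,z]\mapsto g\,f(z)$ defines a $G$-invariant Haefliger structure on $\mathcal U=G\times_KF$.

Linear connections on $\mathcal N$ are the sections of an equivariant affine bundle. A $K$-invariant section of its pullback to $F$ exists by averaging, and determines a $G$-invariant Bott connection on $\mathcal U$. Invariant metrics on $\nu$ exist in the same way. So $\beta$ is represented by invariant forms on $\mathcal U$.

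Now let $M$ be a compact manifold with a representation $\pi_1M\to G$ and an equivariant map $\delta\colon\widetilde M\to G/K$. The quotient $\pi_1M\backslash\delta^*\mathcal U$ is an $F$-bundle over $M$ with a Haefliger structure. Its forms $\beta$ are pulled back from $\mathcal U$.

\emph{Step 2: three models.} The first model has $G_1=\PSL_2(\C)$ and $F=\mathcal N_1=\widehat\C$, with $f$ the identity. Thus $\mathcal U_1=G_1/\mathrm U(1)$. Choose a basis $\omega_0,\omega_1,\omega_2$ of left-invariant holomorphic $1$-forms on $G_1$ such that $\omega_0$ defines the fibres of $G_1\to\widehat\C$, and
\[
d\omega_0=-\omega_1\wedge\omega_0,\qquad d\omega_1=\omega_0\wedge\omega_2 .
\]
Then $\omega_1$ is a complex-linear Bott connection form. For this connection
\[
c_2=(d\omega_1)^2+(d\bar\omega_1)^2=0,\qquad
h_1c_1^2=2(\omega_1+\bar\omega_1)\wedge d\omega_1\wedge d\bar\omega_1 ,
\]
and the latter is a volume form on $\mathcal U_1$. So the fibre integral of $\beta$ is $(Q,0)$ times the volume form of $\mathbb H^3$, with $Q\neq0$.

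For the other two models, identify $\C^*$ with $\{r<0\}\subset C$ as in Section \ref{discs}. The group $G_2=\GL_2^+(\R)$ acts on $N=\C\cup C$. It also acts on $\widehat\C\setminus\{0\}$ by $w\mapsto gw/\det g$, where $w=z/|z|^2$. This second action extends to the non-Hausdorff surface $N'=(\widehat\C\setminus\{0\})\cup C$ by
\[
g\cdot(\theta,r)=\big(g\theta/|g\theta|,\ \Phi_{\log\det g-\log|g\theta|}(r)\big).
\]
The actions on $N$ and $N'$ agree on $\{r>0\}$. Gluing along this set only gives a $G_2$-surface $\mathcal N_2$. The two actions of the subgroup $G_0=\C^*\subset G_2$ agree on all of $C$. So $G_0$ acts on $\mathcal N_0=\widehat\C\cup C$, and the natural maps $\mathcal N_1\to\mathcal N_0\leftarrow\mathcal N_2$ are $G_0$-equivariant local diffeomorphisms.

Choose a smooth function $b(r)$ with compact support in $(-\infty,0)$, such that $r_0+b(r_0)>0$ for some $r_0<0$. Define $\mathrm U(1)$-equivariant maps $f_t\colon\widehat\C\to\mathcal N_0$ by
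\[
f_t(\theta,r)=(\theta,\ r+t\,b(r)),
\]
fixing $0$ and $\infty$. The map $f_0$ is the inclusion. The map $f_1$ lifts to $\mathcal N_2$: use $N$ for $r\le r_0$ and $N'$ for $r\ge r_0$.

The second model $\mathcal U_2$ is given by $G_2$ and this lift of $f_1$. The fibre integral of $\beta$ is an invariant $3$-form on $G_2/\SO(2)=\mathbb H^2\times\R$. It is therefore $\mathbf w$ times the volume form, for some fixed $\mathbf w\in\R^2$. Apply the model to $\Sigma\times S^1$, with Fuchsian holonomy on $\Sigma$ and scalar holonomy $e^t$ on $S^1$. Varying $t$ shows that $\R\mathbf w\subset\Lambda$.

The third model $\mathcal U_0$ is given by $G_0$ and the homotopy $\widehat\C\times[0,1]\to\mathcal N_0$, reparametrised to be constant near its ends. The boundary components of $\mathcal U_0$ are the restrictions of $\mathcal U_1$ and $\mathcal U_2$ to the line $G_0/\mathrm U(1)$. Choose its invariant connection and metric to extend theirs. Since $\dim\mathcal U_0=4$, the forms $\beta$ vanish on it.

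\emph{Step 3: the family.} We use the following facts \cite{Ko,MR}. For $0<\alpha<2\pi/3$, there is a hyperbolic cone structure on $S^3$ with cone angle $\alpha$ along the figure-eight knot. Its holonomy depends smoothly on $\alpha$, and can be normalised so that a meridian and a longitude act by $z\mapsto e^{i\alpha}z$ and $z\mapsto e^{\ell(\alpha)}z$, with $\ell(\alpha)$ real. Its volume is
\[
\Vol(\alpha)=\int_\alpha^{2\pi/3}\operatorname{arccosh}(1+\cos t-\cos2t)\,dt ,
\]
which is not constant.

The rotation through $\alpha$ factors in $\SL_2(\R)$ as
\[
\begin{pmatrix}1&-\tan\frac\alpha2\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ \sin\alpha&1\end{pmatrix}
\begin{pmatrix}1&-\tan\frac\alpha2\\0&1\end{pmatrix}.
\]
Each factor is the commutator of $\operatorname{diag}(2,\frac12)$ with a unipotent matrix depending smoothly on $\alpha$. So a surface $\Sigma_0$ of genus three with one boundary circle has a smooth family of $\SL_2(\R)$-representations with this rotation as boundary holonomy. Together with the scalar $e^{\ell(\alpha)}$, they give representations $\pi_1(\Sigma_0\times S^1)\to G_2$.

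Apply the model $\mathcal U_1$ over the knot exterior $M$, the model $\mathcal U_0$ over $\partial M$, and the model $\mathcal U_2$ over $\Sigma_0\times S^1$. Choose the maps $\delta$ smoothly in $\alpha$ and constant along collars, with a common boundary value in the line $G_0/\mathrm U(1)$. This is possible because the spaces $G/K$ are contractible. The three pieces glue to a smooth family of closed oriented $5$-manifolds $Y_\alpha$ with codimension-two structures.

Any two equivariant maps $\widetilde M\to\mathbb H^3$ sending the boundary into the axis are homotopic through such maps, so by Stokes' theorem they have the same volume. One such map is obtained by collapsing $\partial M$ onto the knot and developing the cone structure. Hence, with a suitable orientation,
\[
\beta(Y_\alpha)\in\Vol(\alpha)\,(Q,0)+\R\mathbf w .
\]
The group $\Lambda$ thus contains an interval of the line $\R(1,0)$, and so the whole line.
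\end{proof}

\begin{cor}\label{framedthree}
The pair of numbers $(c_1^3,\ c_1c_2)$ takes every value in $\R^2$ on framed $3$-blocks.
\end{cor}

\begin{proof}
We use integral homology and Theorem \ref{connected}. Let $z$ lie in the kernel of Proposition \ref{kernel}. Since $H_3(B\Gamma_2^+)=H_3(B\SO(2))=0$, the Gysin sequence of the circle fibration $F\Gamma_2\to B\Gamma_2^+$ lifts $z$ to a class $\bar z\in H_5(F\Gamma_2)$. As $F\Gamma_2$ is $3$-connected, $\bar z$ is spherical.

The stabilisation of $\bar z$ lies in the kernel of $H_5(F\Gamma_3)\to H_5(B\Gamma_3^+)$. Since $F\Gamma_3$ is $4$-connected, the Serre spectral sequence shows that this kernel is a quotient of the finite group $H_6(B\SO(3))$. Let $m$ be the order of that group. Then $m\bar z$ stabilises to zero in $H_5(F\Gamma_3)=\pi_5(F\Gamma_3)$. Example \ref{theta} gives a framed $3$-block whose numbers are $m\beta(z)$, and these fill $\R^2$.
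\end{proof}

\section{Independence of the characteristic classes}\label{proofs}

\subsection{The classes of framed blocks}

The coproduct of $e_n$ is $\sum_{a+b=n}e_a\otimes e_b$. So $z\mapsto\langle z,e_n\rangle t^n$, for $z\in V_n^*$, defines a ring homomorphism $H\to\R[t]$. Let $\mf$ be its kernel. Restriction identifies $\mf_n$ with $P_n^*$.

\begin{thm}\label{ring}
For $n\ge2$, the classes of framed $n$-blocks are exactly the elements of $\mf_n$.
\end{thm}

\begin{proof}
These classes form a group $S_n$ under disjoint union and reversal of orientation, and $S_n\subset\mf_n$ by Lemma \ref{stokes}. Equality holds for $n=2$ by Example \ref{theta}, and for $n=3$ by Corollary \ref{framedthree}. Let $n\ge4$, and assume equality in lower weights.

Put $b_1=\sigma_1$, and $b_k=\sigma_k+(-1)^k\sigma_1^k/k$ for $k\ge2$. The coefficient of $c_k$ in $e_k$ is $(-1)^{k-1}/k$, so
\[
H=\R[b_1,b_2,\dots],\qquad\mf=(b_2,b_3,\dots).
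\]
By \eqref{small}, $[D]\equiv\kappa b_1^2$ modulo $\mf$. Therefore
\[
\jf:=\mf^2+[D]\,\mf=\mf^2+b_1^2\,\mf .
\]
The group $\jf_n$ is generated by the products $\mf_a\mf_{n-a}$ with $2\le a\le n-2$, together with $[D]\,\mf_{n-2}$. By induction and Proposition \ref{product}, $\jf_n\subset S_n$.

The quotient $\mf_n/\jf_n$ has basis $b_n$ and $b_1b_{n-1}$. The polynomials $c_n$ and $c_1c_{n-1}$ vanish on any product of two elements of weight at least two, so they vanish on $\jf_n$. Also
\[
\langle b_n,c_n\rangle=1,\qquad\langle b_1b_{n-1},c_n\rangle=0,\qquad\langle b_1b_{n-1},c_1c_{n-1}\rangle=1 .
\]
They therefore identify $\mf_n/\jf_n$ with $\R^2$. By Proposition \ref{large}, $S_n$ maps onto this quotient, so $S_n=\mf_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n=q+1$. By Theorem \ref{ring} and Lemmas \ref{weil} and \ref{stokes}, the boundaries of framed $n$-blocks realise every functional on $H^{2q+1}(W_q)$. So evaluation maps $H_{2q+1}(F\Gamma_q;\Z)$ onto the dual space.

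We pass to spheres by a Hurewicz argument, as in \cite{Hu85}. By Theorem \ref{connected} and the Freudenthal theorem, $\pi_{2q+1}(F\Gamma_q)$ surjects onto the corresponding stable homotopy group. The stable stems of positive degree are finite. The Atiyah-Hirzebruch spectral sequence therefore shows that some fixed positive integer annihilates the cokernel of the Hurewicz map in degree $2q+1$. Since a real vector space is divisible, evaluation is onto from $\pi_{2q+1}(F\Gamma_q)$ as well.

Represent the required homotopy class by a smooth framed structure on $S^{2q+1}$. By the graph construction and jet transversality \cite[Proposition 5.7]{MM}, it is homotopic to a Haefliger-singular foliation. Injectivity for $W_q$ is immediate, and injectivity for $WO_q$ follows from Lemma \ref{weil}.
\end{proof}

\begin{cor}\label{regular}
Theorem \ref{main} holds with $S^{2q+1}$ replaced by any closed connected oriented $(2q+1)$-manifold $M$. If $M$ has $q$ pointwise independent vector fields, the foliation may be taken regular.
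\end{cor}

\begin{proof}
Pull back along a map $M\to S^{2q+1}$ of degree one, and perturb as before. For the second claim, Thurston's existence theorem \cite{T74b,T76} states that a Haefliger structure on a closed manifold $M$ whose normal bundle embeds in $TM$ is homotopic to a regular foliation. Transport the framing along the homotopy.
\end{proof}

\subsection{Higher degrees}

The change of framing used here is the one in \cite{Hu81}.

\begin{proof}[Proof of Theorem \ref{other}(1)]
Pull a framed structure on $S^{2q+1}$ back to $S^{2q+1}\times\SO(q)$, and rotate its framing by the second coordinate $g$. Up to an exact form, this replaces $h_k$ by $h_k+\tau_k$, where $\tau_k$ is a nonzero constant times $\Tr(g^{-1}dg)^{2k-1}$. The classes $\tau_k$ with $k$ even and $k<q$ are among the exterior generators of $H^*(\SO(q);\R)$, and are real multiples of rational classes.

For a monomial $h_ih_Ic_J$ as in the statement, $c_kc_J=0$ whenever $k\ge i$. So the exact corrections do not affect its class. Now expand the product. On the sphere, $c_J$ is exact, and any term containing $c_J$ and some $h_k$ with $k>i$ has degree greater than $2q+1$. The class is therefore $[h_ic_J]\times\tau_I$.

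For each $I$, choose an integral cycle of $\SO(q)$ that pairs nontrivially with $\tau_I$ and trivially with the other $\tau_{I'}$. Its products with the spheres of Theorem \ref{main} give independent variation.

Injectivity for $d\le2q+2$ follows from Lemma \ref{weil} and Theorem \ref{main}. The Vey basis in degree $2q+4$ consists of the classes $h_1h_2c_J$ with $|J|=q$, which belong to our family when $q\ge3$.
\end{proof}

\subsection{Pontryagin classes}

\begin{lemma}\label{pontryagin}
For each even $m\ge2$ there is a class $z_m\in H_{2m}(B\Gamma_{m+1};\Z)$ with $\langle z_m,c_m\rangle\ne0$. For $m=2$ there is such a class in $H_4(B\Gamma_2;\Z)$.
\end{lemma}

\begin{proof}
The last claim follows from Theorem \ref{connected}, since $H_4(B\Gamma_2^+)\to H_4(B\SO(2))$ is onto.

Put $k=m-1$. Foliate the $2$-torus by parallel circles, and take a Hermitian line bundle of degree one on it. A unitary connection is flat along the leaves, so it lifts the foliation to the total space. Let $L$ be the external tensor product of $k$ copies of this bundle, so that $\int\eu(L)^k=k!$.

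The unit disc bundles $DL$ and $DL^2$ have dimension $2m$ and carry foliations of codimension $m+1$. Fibrewise squaring maps $\partial DL$ to $\partial DL^2$ with degree two. It is a local diffeomorphism near these boundaries and respects the foliations. Gluing along it gives a complex with a map to $B\Gamma_{m+1}$, and a cycle $z_m=DL-2DL^2$.

The normal bundle is the sum of a trivial bundle and the vertical plane bundle $\xi$. So $c_m$ is a nonzero multiple of $\eu(\xi)^m$. The radial field trivialises $\xi$ along the gluing locus, and the resulting relative Euler class is the Thom class on each disc bundle. Hence
\[
\langle z_m,\eu(\xi)^m\rangle=\int\eu(L)^k-2\int\eu(L^2)^k=k!\,(1-2^m)\neq0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{other}(2)]
We take products, as Lawson and Hurder do \cite{Hu24}. Since $\langle z_m,c_m\rangle\ne0$, the $z_m$ are polynomial generators of the ring dual to $\R[c_2,c_4,\dots]$. By Lemma \ref{weil}, the products $z_{m_1}\times\dots\times z_{m_r}$ with $\sum m_i=d/2$ therefore detect all of $H^d(WO_q)$, provided that they exist in codimension $q$. Each factor needs codimension at most $5m_i/4$. So the product needs codimension at most $5d/8\le q$, and we stabilise it to codimension $q$.
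\end{proof}

\section{Discussion}\label{discussion}

The statement one would most like is injectivity of \eqref{universal} in every degree. We have not proved this, and two difficulties remain.

\noindent\textbf{Closed cycles:}
Blocks are relative cycles, so they detect only classes that vanish on boundaries in no trivial way, namely classes that do not come from codimension $q+1$. They say nothing about the rigid secondary classes, or about Pontryagin classes with $8q/5<d\le2q$. Injectivity for all $d\le 2q$ would follow if each $z_m$ of Lemma \ref{pontryagin} could be found in codimension $m$ rather than $m+1$.

\noindent\textbf{Further odd generators:}
A change of framing produces only the $h_k$ with $k$ even, because $\tau_k$ vanishes on $\SO(q)$ for odd $k$. Classes such as $h_1h_3c_J$ are therefore not covered by Theorem \ref{other}. To treat them by the present method, one would need enough blocks that also carry the Borel classes of flat bundles.

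\begin{thebibliography}{99}

\bibitem{Ba} D. Baker, \emph{On a class of foliations and the evaluation of their characteristic classes}, Comment. Math. Helv. \textbf{53} (1978), 334--363.

\bibitem{BB} P. Baum and R. Bott, \emph{Singularities of holomorphic foliations}, J. Differential Geom. \textbf{7} (1972), 279--342.

\bibitem{Bo} R. Bott, \emph{Lectures on characteristic classes and foliations}, Lecture Notes in Math. \textbf{279}, Springer, 1972, 1--94.

\bibitem{BH} R. Bott and A. Haefliger, \emph{On characteristic classes of $\Gamma$-foliations}, Bull. Amer. Math. Soc. \textbf{78} (1972), 1039--1044.

\bibitem{Fu} D. B. Fuks, \emph{Non-trivialit\'e des classes caract\'eristiques de $\mathfrak g$-structures. Applications aux classes caract\'eristiques de feuilletages}, C. R. Acad. Sci. Paris \textbf{284} (1977).

\bibitem{GV} C. Godbillon and J. Vey, \emph{Un invariant des feuilletages de codimension $1$}, C. R. Acad. Sci. Paris \textbf{273} (1971), A92--A95.

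\bibitem{He} J. Heitsch, \emph{Independent variation of secondary classes}, Ann. of Math. \textbf{108} (1978), 421--460.

\bibitem{Hu81} S. Hurder, \emph{On the secondary classes of foliations with trivial normal bundles}, Comment. Math. Helv. \textbf{56} (1981), 307--326.

\bibitem{Hu85} S. Hurder, \emph{The classifying space of smooth foliations}, Illinois J. Math. \textbf{29} (1985), 108--133.

\bibitem{Hu23} S. Hurder, \emph{Characteristic classes for flat $\mathrm{Diff}(M)$-foliations}, arXiv:2311.09160.

\bibitem{Hu24} S. Hurder, \emph{Rigid secondary characteristic classes}, arXiv:2403.09371.

\bibitem{KT} F. Kamber and P. Tondeur, \emph{Foliated bundles and characteristic classes}, Lecture Notes in Math. \textbf{493}, Springer, 1975.

\bibitem{Ko} S. Kojima, \emph{Deformations of hyperbolic $3$-cone-manifolds}, J. Differential Geom. \textbf{49} (1998), 469--516.

\bibitem{MM} L. E. MacDonald and B. McMillan, \emph{Chern-Weil theory for Haefliger-singular foliations}, arXiv:2106.10078, version of March 2025.

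\bibitem{Mc} B. B. McMillan, \emph{Foliation surgeries and the concordance groups of foliated spheres}, arXiv:2511.09053.

\bibitem{MR} A. Mednykh and A. Rasskazov, \emph{Volumes and degeneration of cone-structures on the figure-eight knot}, Tokyo J. Math. \textbf{29} (2006), 445--464.

\bibitem{Mi} T. Mizutani, \emph{On Thurston's construction of a surjective homomorphism $H_{2n+1}(B\Gamma_n,\Z)\to\R$}, Adv. Stud. Pure Math. \textbf{72} (2017).

\bibitem{Ra} O. H. Rasmussen, \emph{Continuous variation of foliations in codimension two}, Topology \textbf{19} (1980), 335--349.

\bibitem{T72} W. Thurston, \emph{Noncobordant foliations of $S^3$}, Bull. Amer. Math. Soc. \textbf{78} (1972), 511--514.

\bibitem{T74a} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.

\bibitem{T74b} W. Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. \textbf{49} (1974), 214--231.

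\bibitem{T76} W. Thurston, \emph{Existence of codimension-one foliations}, Ann. of Math. \textbf{104} (1976), 249--268.

\end{thebibliography}

\end{document}
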